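\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{que}[theorem]{Question}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Singer cycles and the equality case of the $k(GV)$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite $p'$-group acting faithfully on an elementary abelian $p$-group $V$. The $k(GV)$ theorem says that the semidirect product $GV$ has at most $|V|$ conjugacy classes. It is proved that equality holds if and only if $(G,V)$ is a direct product of trivial modules, Singer cycles, and copies of three exceptional linear groups: the dihedral group of order $8$ and the semidihedral group of order $16$ on $\F_3^2$, and the Frobenius group of order $21$ on $\F_2^3$. It is also proved that $k(GV)\le\frac45|V|$ in all other cases. The constant improves to $\frac23$ for $p=3$ and to $\frac12$ for $p=2$, and all three constants are attained. The proof uses a generalized character of $G$ whose values are products of Gauss sums.

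As an application, we determine up to Morita equivalence the blocks of $p$-solvable groups, and the blocks with normal defect group, that attain Brauer's bound $k(B)=|D|$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be a prime. A \textit{coprime pair} $(G,V)$ consists of a finite group $G$ of order prime to $p$ and a finite faithful $\F_pG$-module $V$. We write $GV$ for the semidirect product, and $k(X)$ for the number of conjugacy classes of a finite group $X$.

Brauer \cite[Problem 20]{Br} asked whether the number $k(B)$ of irreducible characters in a $p$-block $B$ is at most the order of a defect group $D$. For $p$-solvable groups, Nagao \cite{Na} reduced this question to the inequality
\begin{equation}\label{eq-kGV}
k(GV)\le |V|
\end{equation}
for coprime pairs. After fundamental work of Kn\"orr \cite{Kn} and Gow \cite{Go}, the inequality was proved for large $p$ by Robinson-Thompson \cite{RT}. Many authors contributed to the remaining primes, and the last case was settled by Gluck-Magaard-Riese-Schmid \cite{GMRS}. The result is known as the \textit{$k(GV)$ theorem}, and Schmid's monograph \cite{Sch} gives a full account. That proof does not identify the extremal pairs. The following problem is studied in \cite[Ch.~12]{Sch} and, to our knowledge, has remained open.

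\medskip
\noindent
{\bf Problem.} Determine all coprime pairs $(G,V)$ with $k(GV)=|V|$.
\medskip

The known irreducible examples are the following, which we call the \textit{basic pairs}.
\begin{itemize}
\item[(a)] $G=1$ and $V=\F_p$.
\item[(b)] $G=\F_q^\times$ acting by multiplication on $V=\F_q$, where $q$ is a power of $p$ (a \textit{Singer cycle}).
\item[(c)] $p=3$, $V=\F_3^2$, and $G$ is dihedral of order $8$ or semidihedral of order $16$.
\item[(d)] $p=2$, $V=\F_2^3$, and $G$ is the Frobenius group of order $21$.
\end{itemize}
The \textit{direct product} of coprime pairs $(G_i,V_i)$ is the pair $(\prod_iG_i,\bigoplus_iV_i)$. Our first result solves the problem.

\begin{theorem}[Theorem \ref{thm-main}]\label{intro-A}
A coprime pair $(G,V)$ satisfies $k(GV)=|V|$ if and only if it is a direct product of basic pairs.
\end{theorem}

In particular, equality forces $G$ to be metabelian, and even abelian when $p\ge5$. The second result shows that all other pairs stay uniformly away from the bound \eqref{eq-kGV}. Put
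$$\kappa_2=\tfrac12,\qquad \kappa_3=\tfrac23,\qquad \kappa_p=\tfrac45\quad(p\ge5).$$

\begin{theorem}[Theorem \ref{thm-main} and Example \ref{eg-sharp}]\label{intro-B}
If a coprime pair $(G,V)$ is not a direct product of basic pairs, then $k(GV)\le\kappa_p|V|$. For $p=2,3,5$ the constant $\kappa_p$ is attained.
\end{theorem}

Call an element $g\ne1$ of $G$ a \textit{partial Singer cycle} if $\langle g\rangle$ is transitive on the nonzero vectors of $[V,g]$. The proofs of Theorems \ref{intro-A} and \ref{intro-B} have two parts.
\begin{itemize}
\item[(1)] If $k(GV)>\kappa_p|V|$, then $G$ is generated by partial Singer cycles (Proposition \ref{prop-gen}). To see this we construct a $\Z[e^{2\pi i/p}]$-linear combination $\psi_V$ of characters of $G$ with $|\psi_V(g)|^2=|V:C_V(g)|$. By Stickelberger's theorem, the $p$-adic valuations of its values detect partial Singer cycles.
\item[(2)] An irreducible coprime pair generated by partial Singer cycles is basic, apart from a two-dimensional case for $p=5$ that is easily excluded (Proposition \ref{prop-class}).
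\end{itemize}

The function $|V:C_V(g)|$ and its use in counting characters are due to Kn\"orr \cite{Kn}. The idea of taking a square root of it, under a self-duality hypothesis, is due to Gow and Robinson-Thompson \cite{Go,RT}. The products of Gauss sums that we use instead occur in Kondo's work on general linear groups \cite{Ko}, and their integrality is closely related to the comparison of Gelfand-Graev endomorphism rings with Brauer character rings by Li-Shotton \cite{LS}. We give a direct proof of what is needed. The inequality \eqref{eq-kGV} is recovered along the way and need not be quoted. Part (2) uses the odd order theorem and the classification of simple groups of order prime to $3$, but not the full classification of finite simple groups.

Robinson \cite{Ro} proved that a block of a $p$-solvable group with $k(B)=|D|$ has abelian defect groups. Theorem \ref{intro-A} leads to a complete list of these blocks.

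\begin{theorem}[Theorem \ref{thm-block}]\label{intro-C}
Let $B$ be a $p$-block of a finite group $X$ with defect group $D$. Assume that $X$ is $p$-solvable or that $D$ is normal in $X$. Then $k(B)=|D|$ if and only if $B$ is Morita equivalent to the group algebra of $A\times GV$, where $A$ is an abelian $p$-group and $(G,V)$ is a direct product of basic pairs.
\end{theorem}

In \S\ref{sec-pre} we collect facts on Gauss sums, cyclotomic integers and linear groups. Part (1) is carried out in \S\ref{sec-char}. Part (2) is carried out in \S\ref{sec-class}, which ends with the proof of Theorems \ref{intro-A} and \ref{intro-B}. Theorem \ref{intro-C} is deduced in \S\ref{sec-app}.

\section{Preliminaries}\label{sec-pre}

All groups are finite, and $\F$ is an algebraic closure of $\F_p$. We put
$$\zeta=e^{2\pi i/p},\qquad \cO=\Z[\zeta],\qquad \pi=1-\zeta$$
(the letter $\pi$ has this meaning except in exponents). For $p=2$ this gives $\cO=\Z$ and $\pi=2$. Congruences are taken in the ring of all algebraic integers. For a group $G$, the $\cO$-span of $\Irr(G)$ is denoted by $R(G)$. For a prime $\ell\ne p$, we denote by $\sigma_\ell$ the Galois automorphism that sends $\zeta$ to $\zeta^\ell$ and fixes the roots of unity of order prime to $p$. Our references for groups and characters are \cite{Hu,Is}.

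\subsection{Gauss sums}

Choose generators $t_q$ of the groups $\F_q^\times\subseteq\F^\times$ that are compatible with the norm maps. This is possible because an inverse limit of nonempty finite sets is nonempty. Choose also an injective homomorphism $\iota:\F^\times\to\C^\times$. For $\lambda\in\F_q^\times$, let $\omega_{q,\lambda}$ be the character of $\F_q^\times$ with $\omega_{q,\lambda}(t_q)=\iota(\lambda)$. Then $\lambda\mapsto\omega_{q,\lambda}$ is an isomorphism from $\F_q^\times$ to its character group, and $\omega_{q^n,\lambda}$ is the composite of $\omega_{q,\lambda}$ with the norm. Define
$$\gamma_q(\lambda)\coloneqq-\sum_{x\in\F_q^\times}\omega_{q,\lambda}(x)\,\zeta^{\Tr x},$$
where $\Tr$ is the trace to $\F_p$. Note that $\sigma_\ell(\gamma_q(\lambda))=\omega_{q,\lambda}(\ell)^{-1}\gamma_q(\lambda)$.

\begin{lemma}\label{lem-gauss}
Let $\lambda\in\F_q^\times$.
\begin{itemize}
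\item[(1)] $\gamma_q(1)=1$. If $\lambda\ne1$, then $|\gamma_q(\lambda)|^2=q$ and $\gamma_q(\lambda)\equiv0\pmod\pi$.
\item[(2)] $\gamma_q(\lambda^p)=\gamma_q(\lambda)$ and $\gamma_{q^n}(\lambda)=\gamma_q(\lambda)^n$.
\item[(3)] If $\lambda\ne1$ does not generate $\F_q^\times$, then $\gamma_q(\lambda)\equiv0\pmod{\pi^2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (1) and (2) are standard, the last formula being the Hasse-Davenport relation \cite[Ch.~11]{IR}. For (3), fix a prime above $p$ with Teichm\"uller character $\tau$, and write $\omega_{q,\lambda}=\tau^{-a}$ with $0<a<q-1$. By Stickelberger's theorem \cite[Prop.~6.13]{Wa}, $\gamma_q(\lambda)$ has the same valuation at this prime as $\pi^{s}$, where $s$ is the sum of the $p$-adic digits of $a$. If $s=1$, then $a$ is a power of $p$ and $\lambda$ is a generator. Hence $s\ge2$ at every prime above $p$.
\end{proof}

\subsection{Mean squares of cyclotomic integers}

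As in Cassels \cite{Ca}, for $x\in\cO$ let $M(x)$ be the average of $|\sigma(x)|^2$ over $\sigma\in\operatorname{Gal}(\mathbb{Q}(\zeta)/\mathbb{Q})$. The inequality of the arithmetic and geometric means gives $M(x)\ge1$ for $x\ne0$. If $x=\sum_{i=0}^{p-1}c_i\zeta^i$ with $c_i\in\Z$, then
\begin{equation}\label{eq-M}
(p-1)M(x)=p\sum_ic_i^2-\Big(\sum_ic_i\Big)^2=\sum_{i<j}(c_i-c_j)^2 .
\end{equation}
Moreover $x\equiv\sum_ic_i\pmod\pi$, and adding the same integer to all the $c_i$ does not change $x$.

\begin{lemma}\label{lem-M}
Let $x,y\in\cO$ be prime to $\pi$.
\begin{itemize}
\item[(1)] If $p\ge5$ and $x\not\equiv\pm1\pmod\pi$, then $M(x)\ge\frac32$.
\item[(2)] If $x\equiv y\pmod{\pi^2}$, then $M(x+y)+(2\kappa_p-1)M(x-y)\ge4$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Write $x=\sum c_i\zeta^i$ with $t=\sum c_i$ between $2$ and $p-2$. Since $\sum c_i^2\ge t$, formula \eqref{eq-M} gives $M(x)\ge t(p-t)/(p-1)\ge 2(p-2)/(p-1)\ge\frac32$.

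(2) If $p=2$ or $x=y$, then $x+y$ is twice a nonzero element of $\cO$, so $M(x+y)\ge4$. Let $p$ be odd and $x\ne y$. Then $x+y\equiv 2x\pmod\pi$, so $M(x+y)\ge1$. If $p=3$, then $3$ divides $x-y$, so $M(x-y)\ge9$, which suffices since $2\kappa_3-1=\frac13$.

Let $p\ge5$, so that $2\kappa_p-1=\frac35$. Write $x-y=\sum c_i\zeta^i$ with $\sum c_i=0$, and put $n=\sum c_i^2$. Then $n$ is even and $M(x-y)=pn/(p-1)$. We have $n\ge4$, because $\zeta^i-\zeta^j$ is not divisible by $\pi^2$ for $i\ne j$. If $n\ge6$ or $p=5$, then $M(x-y)\ge5$, which suffices. Finally let $n=4$ and $p\ge7$. Then exactly four of the $c_i$ are odd, so $x+y=(x-y)+2y$ also has an expression with exactly four odd coefficients. By \eqref{eq-M}, $M(x+y)\ge4(p-4)/(p-1)\ge2$. As $M(x-y)>4$, the claim follows.
\end{proof}

\subsection{Finite linear groups}

An irreducible module is \textit{primitive} if it is not induced from a proper subgroup. Normal subgroups act homogeneously on a primitive module. In particular, the abelian normal subgroups of a primitive subgroup of $\GL_e(\C)$ are central, and such a group is not nilpotent if $e\ge2$. We shall use the following classical results.

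\begin{theorem}\label{thm-quoted}
\hfill
\begin{itemize}
\item[(1)] (Kantor \cite{Ka}) A subgroup of $\GL_e(q)$ containing a Singer cycle has a normal subgroup $\GL_{e/s}(q^s)$, naturally embedded, for some divisor $s$ of $e$.
\item[(2)] (Blichfeldt \cite[Ch.~IV]{Bl}) Let $g$ belong to a finite primitive subgroup of $\GL_e(\C)$. If all eigenvalues of $g$ lie at angular distance at most $60^\circ$ from one of them, then $g$ is scalar.
\item[(3)] (Shephard-Todd \cite{ST}) If a finite primitive subgroup of $\GL_e(\C)$ is generated by complex reflections of order $4$, then $e\le2$.
\item[(4)] (Feit-Thompson \cite{FT}; Thompson, see \cite{Gl}) Groups of odd order are solvable. The non-abelian simple groups of order prime to $3$ are the Suzuki groups $\mathrm{Sz}(2^n)$ with $n\ge3$ odd.
\item[(5)] (Suzuki \cite{Su}) The group $S=\mathrm{Sz}(2^n)$ has $|\mathrm{Out}(S)|=n$ and contains a dihedral group of order $2(2^n-1)$. Its involutions are all conjugate, and their centralizers in $S$ have exponent $4$.
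\end{itemize}
\end{theorem}

\section{Gauss sums and characters of coprime linear groups}\label{sec-char}

In this section we attach a class function to every module of a $p'$-group, prove that it lies in $R(G)$, and use it to estimate $k(GV)$.

\begin{definition}
Let $g$ be an automorphism of $p'$-order of a finite $\F_p$-space $V$. Write $V\cong\bigoplus_i\F_{q_i}$ in such a way that $g$ acts on the $i$-th summand as multiplication by some $\lambda_i$. We set
$$\psi_V(g)\coloneqq\prod_i\gamma_{q_i}(\lambda_i).$$
\end{definition}

By Lemma \ref{lem-gauss}(2), this depends only on the characteristic polynomial of $g$. So for an $\F_pG$-module $V$ of a $p'$-group $G$ we obtain a class function $\psi_V$ on $G$, and $\psi_{V\oplus V'}=\psi_V\psi_{V'}$. The next lemma is immediate from Lemma \ref{lem-gauss}.

\begin{lemma}\label{lem-psi}
Let $(G,V)$ be a coprime pair and $1\neq g\in G$. Then $\psi_V(1)=1$, $|\psi_V(g)|^2=|V:C_V(g)|$ and $\psi_V(g)\equiv0\pmod\pi$. If $g$ is not a partial Singer cycle, then $\psi_V(g)\equiv0\pmod{\pi^2}$.
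\end{lemma}

\subsection{A product formula}

We need a form of the Hasse-Davenport product formula in which the $\ell$-th roots need not lie in the ground field. Identities of this kind are familiar from the theory of local constants \cite{De}. We prove it by the usual $L$-series method \cite[Ch.~11]{IR}.

\begin{lemma}\label{lem-HD}
Let $\ell\ne p$ be a prime. For $\lambda\in\F_q^\times$, let $P_q(\lambda)$ be the value of $\psi$ at multiplication by $X$ on $\F_q[X]/(X^\ell-\lambda)$. Then
$$P_q(\lambda)=\sigma_\ell(\gamma_q(\lambda))\,P_q(1).$$
\end{lemma}
\begin{proof}
Put $\omega_{q,\lambda}(0)=0$, also when $\lambda=1$. For a monic $f\in\F_q[X]$ with roots $x_1,\dots,x_m$, let
$$\Lambda(f)=\omega_{q,\lambda}(x_1\cdots x_m)\,\zeta^{\Tr(x_1^\ell+\dots+x_m^\ell)} .$$
Since $\Lambda$ is multiplicative, the Euler product gives
$$L(T)\coloneqq\sum_f\Lambda(f)T^{\deg f}=\exp\sum_{n\ge1}S_n\frac{T^n}{n},\qquad S_n=\sum_{x\in\F_{q^n}^\times}\omega_{q^n,\lambda}(x)\zeta^{\Tr x^\ell}.$$
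For $y\in\F_{q^n}^\times$ one has $\sum_{x^\ell=y}\omega_{q^n,\lambda}(x)=\sum_{\mu^\ell=\lambda}\omega_{q^n,\mu}(y)$, with $x$ and $\mu$ in $\F_{q^n}^\times$, as one sees by comparing Fourier coefficients. Hence $S_n=-\sum_{\mu^\ell=\lambda}\gamma_{q^n}(\mu)$. Let $X^\ell-\lambda$ have $r(\lambda)$ irreducible factors over $\F_q$, the $j$-th having degree $d_j$ and a root $\mu_j$. Lemma \ref{lem-gauss}(2) now yields
$$L(T)=\prod_j\big(1-\gamma_{q^{d_j}}(\mu_j)T^{d_j}\big).$$
So the coefficient of $T^\ell$ in $L(T)$ is $(-1)^{r(\lambda)}P_q(\lambda)$.

On the other hand, the monic polynomials of degree $\ell$ are parameterized by the elementary symmetric functions $e_1,\dots,e_\ell\in\F_q$ of their roots. By Newton's identities, $\sum x_i^\ell$ equals $(-1)^{\ell-1}\ell e_\ell$ plus a polynomial in $e_1,\dots,e_{\ell-1}$. Summing over $e_\ell$ first, we obtain
$$(-1)^{r(\lambda)}P_q(\lambda)=C\,\omega_{q,\lambda}(-1)^{\ell-1}\sigma_\ell(\gamma_q(\lambda))$$
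with $C$ independent of $\lambda$. Taking $\lambda=1$ gives $C=(-1)^{r(1)}P_q(1)$.

It remains to check that $(-1)^{r(\lambda)-r(1)}=\omega_{q,\lambda}(-1)^{\ell-1}$. If $\ell=2$, both sides equal $1$ exactly when $\lambda$ is a square in $\F_q$. Let $\ell$ be odd. The roots of $X^\ell-\lambda$ can be indexed by $\Z/\ell\Z$ so that the $q$-th power map acts as $i\mapsto qi+b$. This permutation has sign $(-1)^{\ell-r(\lambda)}$. Translations are even permutations, so the sign does not depend on $\lambda$.
\end{proof}

\subsection{Integrality}

\begin{proposition}\label{prop-int}
Let $G$ be a $p'$-group and $V$ a finite $\F_pG$-module. Then $\psi_V\in R(G)$.
\end{proposition}
\begin{proof}
We use induction on $|G|$. By Brauer's induction theorem, $1_G=\sum_i\Ind_{H_i}^G\eta_i$ with nilpotent subgroups $H_i$ and generalized characters $\eta_i$. Then $\psi_V=\sum_i\Ind_{H_i}^G(\eta_i\,\psi_V|_{H_i})$, so we may assume that $G$ is nilpotent. As $\psi$ is multiplicative in $V$, we may also assume that $V$ is irreducible, and then that it is faithful.

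\smallskip
\textit{Case 1: $G$ is abelian.} Then $V=\F_q$ and $G\le\F_q^\times$. For $x\in\F_q^\times$, the map $\hat x:\lambda\mapsto\omega_{q,\lambda}(x)$ is a linear character of $\F_q^\times$, and
\begin{equation}\label{eq-ab}
\psi_V=-\sum_{x\in\F_q^\times}\zeta^{\Tr x}\,\hat x .
\end{equation}
This proves the proposition for all modules on which $G$ acts through an abelian quotient.

\smallskip
\textit{Case 2: $V$ is imprimitive.} Then $V=\Ind_N^GW$ for a maximal subgroup $N$, which is normal of prime index $\ell$. Let $Y$ be the direct sum of $\dim W$ copies of $\F_p[G/N]$. By Case 1, $\psi_Y\in R(G)$.

Let $g\in G\setminus N$, and decompose $W\cong\bigoplus\F_{q_i}$ so that $g^\ell$ acts by scalars $\lambda_i$. With $g$ acting as $X$, we have $V\cong\bigoplus\F_{q_i}[X]/(X^\ell-\lambda_i)$ and $Y\cong\bigoplus\F_{q_i}[X]/(X^\ell-1)$. By Lemma \ref{lem-HD} it follows that $\psi_V=\Theta\,\psi_Y$, where
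$$\Theta(g)=\begin{cases}\prod_{t\in G/N}\psi_W(t^{-1}gt),&g\in N,\\ \sigma_\ell(\psi_W(g^\ell)),&g\notin N.\end{cases}$$
By induction $\psi_W\in R(N)$. Since $-1=\zeta+\dots+\zeta^{p-1}$, every element of $\cO$ is a sum of powers of $\zeta$. So if $Z=\langle z\rangle$ has order $p$, there is an ordinary character $\theta$ of $N\times Z$ with $\theta(x,z)=\psi_W(x)$ for all $x\in N$. Then $\theta(x,z^\ell)=\sigma_\ell(\psi_W(x))$. The character of $G\times Z$ that is tensor induced from $\theta$ takes at $(g,z)$ the value $\prod_t\theta(t^{-1}gt,z)$ if $g\in N$, and $\theta(g^\ell,z^\ell)$ otherwise. This value is $\Theta(g)$, so $\Theta\in R(G)$.

\smallskip
\textit{Case 3: $V$ is primitive and $G$ is not abelian.} Abelian normal subgroups of $G$ act homogeneously and are therefore cyclic. By \cite[III.7.6]{Hu}, the Sylow subgroups of odd order are cyclic, and the Sylow $2$-subgroup has a cyclic subgroup of index $2$. So $G$ has a cyclic subgroup $N$ of index $2$, and $p$ is odd. The restriction of $V$ to $N$ is irreducible, since otherwise $V$ would be induced from $N$. Hence $V$ is a field on which $N$ acts by multiplications, and the elements of $G\setminus N$ are semilinear for an automorphism of order $2$. Thus $V=\F_{q^2}$ and $G\le\Gamma\coloneqq\F_{q^2}^\times\rtimes\langle s\rangle$, where $s(v)=v^q$. It suffices to show that $\psi_V\in R(\Gamma)$.

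Consider \eqref{eq-ab} for the field $\F_{q^2}$. If $x\notin\F_q$, then $\hat x$ and $\widehat{x^q}$ have the same coefficient, and their sum extends to the character $\Ind\hat x$ of $\Gamma$, which vanishes outside $\F_{q^2}^\times$. If $x\in\F_q^\times$, write $x=y^{q+1}$. For $a\in\F_{q^2}^\times$ we get
$$\hat x(a)=\omega_{q^2,a^{q+1}}(y)=\omega_{q,a^{q+1}}(x),$$
so $\hat x$ extends to the linear character $as^i\mapsto\omega_{q,a^{q+1}}(x)$ of $\Gamma$. In this way \eqref{eq-ab} extends to some $\Theta\in R(\Gamma)$. The trace of $\F_{q^2}$ restricts to twice the trace of $\F_q$, so $\Theta(as)=\sigma_2(\gamma_q(a^{q+1}))$.

The $\F_q$-linear map $as$ is not scalar and has square $a^{q+1}$. So $V\cong\F_q[X]/(X^2-a^{q+1})$ with $as$ acting as $X$. By Lemma \ref{lem-HD}, $\psi_V=\Theta\,\psi_Y$ for $Y=\F_q[\Gamma/\F_{q^2}^\times]$, and $\psi_Y\in R(\Gamma)$ by Case 1.
\end{proof}

\subsection{Generation by partial Singer cycles}

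Let $(G,V)$ be a coprime pair. For $\chi\in\Irr(GV)$ and $\theta\in\Irr(G)$, put
$$a(\chi,\theta)\coloneqq\frac1{|G|}\sum_{g\in G}\psi_V(g)\chi(g)\overline{\theta(g)} .$$
These numbers lie in $\cO$ by Proposition \ref{prop-int}. By Lemma \ref{lem-psi},
\begin{equation}\label{eq-cong}
|G|\,a(\chi,\theta)\equiv\chi(1)\theta(1)\pmod\pi .
\end{equation}
Both $\theta(1)$ and, by It\^o's theorem, $\chi(1)$ divide $|G|$. So every $a(\chi,\theta)$ is prime to $\pi$.

Two elements of $G$ are conjugate in $GV$ only if they are conjugate in $G$, and $|C_{GV}(g)|=|C_G(g)||C_V(g)|$. The second orthogonality relation for $GV$ therefore gives
$$\sum_\chi a(\chi,\theta)\overline{a(\chi,\theta')}=\frac1{|G|}\sum_{g\in G}|\psi_V(g)|^2|C_V(g)|\,\overline{\theta(g)}\theta'(g)=|V|\,\delta_{\theta,\theta'} .$$
Averaging over the Galois group, we obtain
\begin{equation}\label{eq-sum}
\sum_\chi M(a(\chi,\theta))=|V|,\qquad \sum_\chi M\big(a(\chi,\theta)\pm a(\chi,\theta')\big)=2|V|\quad(\theta\ne\theta').
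\end{equation}
The first sum has $k(GV)$ terms, each at least $1$, which recovers \eqref{eq-kGV}. Comparing two different characters $\theta$ gives more.

\begin{proposition}\label{prop-gen}
Let $(G,V)$ be a coprime pair with $k(GV)>\kappa_p|V|$. Then
\begin{itemize}
\item[(1)] $\theta(1)\equiv\pm1\pmod p$ for all $\theta\in\Irr(G)$;
\item[(2)] $G$ is generated by partial Singer cycles.
\end{itemize}
\end{proposition}
\begin{proof}
(1) This is automatic for $p\le3$. Let $p\ge5$ and $\theta(1)\not\equiv\pm1\pmod p$. By \eqref{eq-cong}, $a(\chi,\theta)\equiv\theta(1)a(\chi,1_G)\pmod\pi$. So for each $\chi$, at least one of $a(\chi,\theta)$ and $a(\chi,1_G)$ is not congruent to $\pm1$. Lemma \ref{lem-M}(1) and \eqref{eq-sum} give $2|V|\ge\frac52k(GV)$, a contradiction.

(2) The partial Singer cycles generate a normal subgroup $N$. Suppose that $N\ne G$, and take $1_G\ne\theta\in\Irr(G/N)$. There is a sign $\varepsilon$ with $\theta(1)\equiv\varepsilon\pmod{\pi^2}$: for odd $p$ this follows from (1), and for $p=2$ it holds because $\theta(1)$ is odd. By Lemma \ref{lem-psi},
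$$|G|\big(a(\chi,\theta)-\theta(1)a(\chi,1_G)\big)=\sum_{g\notin N}\psi_V(g)\chi(g)\big(\overline{\theta(g)}-\theta(1)\big)\equiv0\pmod{\pi^2}.$$
Hence Lemma \ref{lem-M}(2) applies to $x=a(\chi,\theta)$ and $y=\varepsilon a(\chi,1_G)$. Summing over $\chi$ and using \eqref{eq-sum}, we find
$$4k(GV)\le2|V|+(2\kappa_p-1)\cdot2|V|=4\kappa_p|V|,$$
again a contradiction.
\end{proof}

\section{Coprime groups generated by partial Singer cycles}\label{sec-class}

The aim of this section is to prove the following proposition and to combine it with Proposition \ref{prop-gen}.

\begin{proposition}\label{prop-class}
Let $(G,V)$ be a coprime pair such that $V$ is irreducible and $G$ is generated by partial Singer cycles. Then either $(G,V)$ is basic, or $p=5$ and $G$ has an irreducible character of degree $2$.
\end{proposition}

In \S\ref{sec-imp} and \S\ref{sec-prim} we keep these hypotheses and use the following notation. Let $\F_q=\End_G(V)$ and $e=\dim_{\F_q}V$. Note that $Z(G)\le\F_q^\times$. If $e=1$, then $G\le\F_q^\times$ is trivial or contains a generator, and $(G,V)$ is of type (a) or (b). So we assume that $e\ge2$.

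As $G$ is a $p'$-group, the absolutely irreducible $\F_qG$-module $V$ lifts to a faithful irreducible $\C G$-module $W$ of dimension $e$, with character $\varphi$. For a partial Singer cycle $g$, put $c=c(g)=\dim_{\F_q}[V,g]$. Then $q^c\ge3$, the order of $g$ is $q^c-1$, and the eigenvalues of $g$ on $W$ are
\begin{equation}\label{eq-spec}
\lambda,\lambda^q,\dots,\lambda^{q^{c-1}}\ \text{(each once)},\qquad 1\ \text{($e-c$ times)},
\end{equation}
where $\lambda\in\C$ is a primitive $(q^c-1)$-th root of unity.

\subsection{The imprimitive case}\label{sec-imp}

\begin{lemma}\label{lem-perm}
Suppose that a partial Singer cycle $g$ permutes the summands of a decomposition $W=W_1\oplus\dots\oplus W_m$ non-trivially. Then $(q,c)=(3,1)$ or $(2,2)$. The permutation is a single cycle of length $c+1$, and the summands that it moves have dimension $1$.
\end{lemma}
\begin{proof}
A cycle of length $n$ on summands of dimension $w$ contributes $w$ cosets of the group of $n$-th roots of unity to the list of eigenvalues of $g$. So \eqref{eq-spec} contains a coset $C$ of the group of $\ell$-th roots of unity, for some prime $\ell$.

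Suppose that $1\notin C$. Then $\ell\le c$, and $\lambda^{q^i-q^j}$ has order $\ell$ for some $0\le j<i<c$. With $b=\gcd(i-j,c)\le c/2$, we obtain the contradiction
$$\ell=\frac{q^c-1}{q^b-1}>q^{c-b}\ge2^{\lceil c/2\rceil}\ge c .$$
Hence $1\in C$. Then $\ell=q^c-1$ and $\ell-1\le c$, so $(q,c)=(3,1)$ or $(2,2)$. In both cases $g$ has prime order $c+1$. Each non-trivial cycle thus contributes $wc$ eigenvalues different from $1$, and there are only $c$ such eigenvalues in total.
\end{proof}

\begin{lemma}\label{lem-imp}
If $W$ is imprimitive, then $(G,V)$ is of type (c) or (d).
\end{lemma}
\begin{proof}
Take a system of imprimitivity. Some partial Singer cycle acts on it non-trivially. By Lemma \ref{lem-perm}, $q=p\in\{2,3\}$ and the system consists of $e$ lines. The transitive group induced on these lines is generated by transpositions if $p=3$, and by $3$-cycles if $p=2$. So it is $S_e$ or $A_e$, respectively. Its order is prime to $p$, whence $(p,e)=(3,2)$ or $(2,3)$.

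The non-abelian $3'$-subgroups of $\GL_2(3)$ are $Q_8$, $D_8$ and $SD_{16}$, and $Q_8$ contains no partial Singer cycle. The non-abelian subgroups of odd order of $\GL_3(2)$ are Frobenius groups of order $21$.
\end{proof}

\subsection{The primitive case}\label{sec-prim}

Together with Lemma \ref{lem-imp}, the next lemma proves Proposition \ref{prop-class}.

\begin{lemma}\label{lem-prim}
If $W$ is primitive, then $q=5$ and $e=2$.
\end{lemma}
\begin{proof}
\textit{Step 1: $c(g)<e$ for every partial Singer cycle $g$.} Otherwise Theorem \ref{thm-quoted}(1) applies, and $s=e$ because $G$ is a $p'$-group. Then $G$ has a non-central abelian normal subgroup, contrary to primitivity. In particular, $1$ is an eigenvalue of $g$.

\smallskip
\textit{Step 2: we may assume that $q\in\{3,4\}$.} Let $g$ be a partial Singer cycle. Replacing $W$ by a Galois conjugate, we may take $\lambda=e^{2\pi i/(q^c-1)}$ in \eqref{eq-spec}. If $q\ge7$, then all eigenvalues of $g$ are within $60^\circ$ of $1$, because $q^{c-1}/(q^c-1)\le1/(q-1)\le\frac16$. If $q=5$ and $c\ge2$, then they are within $60^\circ$ of $\lambda^{5^{c-2}}$, because $4\cdot5^{c-2}/(5^c-1)\le\frac16$. Both cases contradict Theorem \ref{thm-quoted}(2). So if $q\ge5$, then $q=5$ and $G$ is generated by complex reflections of order $4$. In that case $e=2$ by Theorem \ref{thm-quoted}(3), as claimed.

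If $q=2$, then $G$ has odd order and is solvable. It has a non-trivial abelian normal subgroup, which must lie in $Z(G)=1$. This is impossible.

From now on $q\in\{3,4\}$, and we seek a contradiction. Let $E$ be minimal among the non-central normal subgroups of $G$. Then $E$ is non-abelian, $Z(E)\le Z(G)$, and $E/Z(E)$ is a chief factor of $G$.

\smallskip
\textit{Step 3: $E$ is irreducible on $W$.} Since $E$ acts homogeneously, $W=W_1\otimes W_2$ with $W_1$ an irreducible $E$-module of dimension at least $2$, and each $g\in G$ acts as some $g_1\otimes g_2$. Suppose that $\dim W_2\ge2$, and let $g$ be a partial Singer cycle. As $g$ has a simple eigenvalue, neither $g_1$ nor $g_2$ is scalar. Choose eigenvalues $\alpha\ne\alpha'$ of $g_1$ and $\beta\ne\beta'$ of $g_2$, and write
$$\alpha\beta=\lambda^{a_1},\quad\alpha'\beta'=\lambda^{a_2},\quad\alpha\beta'=\lambda^{a_3},\quad\alpha'\beta=\lambda^{a_4},\qquad a_i\in\{0,1,q,\dots,q^{c-1}\}.$$
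By \eqref{eq-spec}, no nonzero value is repeated among the $a_i$. The sums $a_1+a_2$ and $a_3+a_4$ are congruent modulo $q^c-1$. Both are less than $q^c-1$ since $q\ge3$, so they are equal. The uniqueness of $q$-adic expansions forces all $a_i$ to be $0$. This contradicts $\beta\ne\beta'$.

\smallskip
\textit{Step 4: if $q=3$, then the partial Singer cycles with $c=1$ lie in $O_2(G)$, and there is one with $c\ge2$.} If $c(t)=c(t')=1$, then $\langle t,t'\rangle$ acts faithfully on $[V,t]+[V,t']$ by coprimeness. It is thus a $3'$-subgroup of $\GL_2(3)$, hence a $2$-group. The first claim follows from the Baer-Suzuki theorem. The second follows because $G$ is not nilpotent.

\smallskip
\textit{Step 5: $E$ is not solvable.} Suppose that it is. Then $1\ne E'\le Z(G)\le\F_q^\times$, so $E$ is nilpotent. By minimality it is an $r$-group for the prime $r=q-1$. By Step 3, $\varphi|_E$ is faithful and irreducible, and so vanishes outside $Z(E)$. Hence $e^2=|E:Z(E)|$, and coset representatives of $Z(E)$ in $E$ form a basis of $\End_\C(W)$. The trace of conjugation by $h\in G$ in this basis is
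$$|\varphi(h)|^2=\sum_{x\in C_{E/Z(E)}(h)}[h,x],$$
where the commutators are scalars. This is the sum of the values of a linear character of an $r$-group. Therefore
\begin{equation}\label{eq-power}
|\varphi(h)|^2\ \text{is $0$ or a power of $r$, for all }h\in G .
\end{equation}

Let $g$ be a partial Singer cycle. Its eigenvalues on $W\otimes W^*$ are $1$, $\lambda^{\pm q^i}$ and $\lambda^{q^i-q^j}$, and $\lambda$ does occur by Step 1. Since $\varphi\overline\varphi$ is rational, all primitive $(q^c-1)$-th roots of unity occur. The numbers $\lambda^{q^i-q^j}$ are not primitive, because $q-1$ divides the exponent. So Euler's function $\phi$ satisfies $\phi(q^c-1)\le2c$. The bound $\phi(m)\ge\sqrt{m/2}$ leaves $c\le4$ for $q=3$ and $c\le3$ for $q=4$. As $\phi(26)=12$, $\phi(80)=32$, $\phi(15)=8$ and $\phi(63)=36$, we conclude that $(q,c)$ is $(3,1)$, $(3,2)$ or $(4,1)$.

If $q=3$, we can choose $g$ with $c=2$ by Step 4. Then $\varphi(g)=e-2\pm\sqrt{-2}$, where $e\ge4$ is a power of $2$. So $|\varphi(g)|^2=(e-2)^2+2$ is larger than $2$ and congruent to $2$ modulo $4$, contrary to \eqref{eq-power}.

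If $q=4$, then $c=1$ and $|\varphi(g)|^2=e^2-3e+3\equiv3\pmod9$, since $e$ is a power of $3$. By \eqref{eq-power}, $e=3$. So the group $G$ of odd order has a chief factor of order $9$. This is impossible, because the subgroups of odd order of $\GL_2(3)$ are $3$-groups and act reducibly.

\smallskip
\textit{Step 6: the final contradiction.} By Step 5 and Theorem \ref{thm-quoted}(4), $q=3$. The group $E$ is perfect by minimality, so it is a central product of quasisimple groups that are permuted transitively by $G$. Let $L$ be one of them. Then $S=L/Z(L)\cong\mathrm{Sz}(2^n)$ for some odd $n$.

We claim that every partial Singer cycle $g$ normalizes $L$. For $c=1$ this holds because $O_2(G)$ centralizes $E$. Let $c\ge2$, and suppose that the $\langle g\rangle$-orbit of $L$ has length $m\ge2$. As $L$ is normal in $E$ and $E=LC_E(L)$, the span $\mathcal A$ of $L$ in $\End_\C(W)$ is a full matrix algebra of degree at least $2$. The element $g^m$ induces an automorphism of finite order of $\mathcal A$, so it fixes an idempotent $u\ne0,1$. The idempotents $g^iug^{-i}$ commute with one another. Moreover $gug^{-1}\ne u$, since $gug^{-1}$ centralizes $\mathcal A$. So $g$ permutes the common eigenspaces of these idempotents non-trivially, contrary to Lemma \ref{lem-perm}. The claim follows, and $E=L$.

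By Step 3, $C_G(E)=Z(G)$, so $G/Z(G)$ embeds in $\mathrm{Aut}(S)$. Choose a partial Singer cycle $g$ with $c\ge2$, and let $t$ be the involution in $\langle g\rangle$. By Step 1, $\langle g\rangle\cap Z(G)=1$. We now apply Theorem \ref{thm-quoted}(5). The images of $t$ and $g^n$ lie in $S$ and commute, so $3^c-1$ divides $4n$. As $n$ is odd, $c$ is odd and $(3^c-1)/2$ divides $n$. In particular $n\ge13$. Next, there is a conjugate $t'$ of $t$ such that $tt'$ has order at least $2^n-1$. The group $\langle t,t'\rangle$ acts faithfully on $[V,t]+[V,t']$, which has dimension at most $2c$. Elements of $\GL_{2c}(3)$ have order less than $3^{2c}$, so
$$2^n\le3^{2c}\le(4n+1)^2 .$$
This is false for $n\ge13$.
\end{proof}

\subsection{Proof of Theorems \ref{intro-A} and \ref{intro-B}}

\begin{theorem}\label{thm-main}
For a coprime pair $(G,V)$, the following are equivalent.
\begin{itemize}
\item[(i)] $k(GV)=|V|$;
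\item[(ii)] $k(GV)>\kappa_p|V|$;
\item[(iii)] $(G,V)$ is a direct product of basic pairs.
\end{itemize}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii) is clear.

(ii)$\Rightarrow$(iii) By Proposition \ref{prop-gen}(2), $G$ is generated by partial Singer cycles. Write $V=\bigoplus_iV_i$ with irreducible $V_i$. For a partial Singer cycle $g$, the $\langle g\rangle$-module $[V,g]=\bigoplus_i[V_i,g]$ is irreducible, so $g$ acts non-trivially on exactly one $V_i$. Let $G_i$ be generated by the partial Singer cycles that act non-trivially on $V_i$. Then $(G,V)$ is the direct product of the pairs $(G_i,V_i)$, and Proposition \ref{prop-class} applies to each of them. Its exceptional case is ruled out by Proposition \ref{prop-gen}(1), since $2\not\equiv\pm1\pmod5$.

(iii)$\Rightarrow$(i) Both $k(GV)$ and $|V|$ are multiplicative in direct products, so we may assume that $(G,V)$ is basic. By Clifford theory, $k(GV)=\sum_\nu k(G_\nu)$, where $\nu$ runs over representatives of the $G$-orbits on $\Irr(V)$. This sum is $p$ in type (a) and $(q-1)+1$ in type (b). It is $5+2+2$ or $7+2$ in type (c), and $5+3$ in type (d).
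\end{proof}

\begin{example}\label{eg-sharp}
Let $G\le\F_q^\times$ have order $m$ and act on $V=\F_q$. Then $k(GV)=m+(q-1)/m$. For $(q,m)=(16,3)$, $(9,4)$ and $(5,2)$ we get $k(GV)=8$, $6$ and $4$. So the constants $\kappa_2$, $\kappa_3$ and $\kappa_5$ are attained.
\end{example}

\section{Applications}\label{sec-app}

In this section blocks are taken over $\F$. We use Gallagher's theorem \cite{Ga}: for a normal subgroup $N$ of a group $Y$,
\begin{equation}\label{eq-gal}
k(Y)\le k(N)\,k(Y/N),
\end{equation}
and equality holds if and only if $C_{Y/N}(yN)=C_Y(y)N/N$ for all $y\in Y$.

\subsection{Proof of Theorem \ref{intro-C}}

We first follow the case of equality through Nagao's reduction \cite{Na}; compare \cite{Ro}.

\begin{lemma}\label{lem-nagao}
Let $Y$ be a $p$-solvable group with $O_{p'}(Y)=1$. Then $k(Y)\le|Y|_p$. If equality holds, then $Y\cong A\times GV$, where $A$ is an abelian $p$-group and $(G,V)$ is a direct product of basic pairs.
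\end{lemma}
\begin{proof}
We may assume that $Y\ne1$. Let $P=O_p(Y)$, $\Phi=\Phi(P)$ and $N=O_{p,p'}(Y)=P\rtimes G$. By the Hall-Higman lemma, $(G,P/\Phi)$ is a coprime pair. By \eqref{eq-gal}, \eqref{eq-kGV} and induction applied to $Y/N$,
$$k(Y)\le k(N)\,k(Y/N)\le k(\Phi)\,k(N/\Phi)\,|Y/N|_p\le|\Phi|\,|P/\Phi|\,|Y/N|_p=|Y|_p .$$

Suppose that equality holds throughout. Then $Y=C_Y(y)N$ for all $y\in N$, so $Y$ fixes every conjugacy class of $N/P$. These classes have length prime to $p$. So the centralizer in $N/P$ of a Sylow $p$-subgroup of $Y$ meets every class, and hence equals $N/P$. But $N/P$ contains its own centralizer in $Y/P$, again by the Hall-Higman lemma. Therefore $Y=N$.

Next, $\Phi$ is abelian, and equality holds in \eqref{eq-gal} for $\Phi\trianglelefteq Y$. For $y\in\Phi$ this gives $Y=C_Y(y)\Phi=C_Y(y)$, so $\Phi$ is central in $Y$. For $y\in P$ it gives $P\le C_Y(y)\Phi=C_Y(y)$, so $P$ is abelian. Thus $P=A\times V$ with $A=C_P(G)$ and $V=[P,G]$. Since $\Phi\le A$, the group $V$ is elementary abelian. Now $Y=A\times GV$ and $k(GV)=|V|$, and Theorem \ref{thm-main} applies.
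\end{proof}

\begin{theorem}\label{thm-block}
Let $B$ be a block of $\F X$ with defect group $D$, where $X$ is $p$-solvable or $D$ is normal in $X$. The following are equivalent.
\begin{itemize}
\item[(i)] $k(B)=|D|$;
\item[(ii)] $B$ is Morita equivalent to $\F[A\times GV]$, where $A$ is an abelian $p$-group and $(G,V)$ is a direct product of basic pairs.
\end{itemize}
\end{theorem}
\begin{proof}
(ii)$\Rightarrow$(i) The numbers $k(B)$ and $|D|$ are Morita invariants, being the dimension of the center and the largest elementary divisor of the Cartan matrix. The algebra $\F[A\times GV]$ is a single block with defect group $A\times V$, and its center has dimension $|A||V|$ by Theorem \ref{thm-main}.

(i)$\Rightarrow$(ii) By K\"ulshammer's structure theorems (\cite{Ku1} for $p$-solvable groups, \cite{Ku2} for normal defect groups), $B$ is Morita equivalent to a twisted group algebra $\F_\alpha Y$. Here $Y$ is $p$-solvable, $O_{p'}(Y)=1$, and $D$ is a Sylow $p$-subgroup of $Y$. So $k(B)$ is the number of $\alpha$-regular classes of $Y$, and
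$$|D|=k(B)\le k(Y)\le|D|$$
by Lemma \ref{lem-nagao}. Hence $Y\cong A\times\prod_iG_iV_i$ with $A$ an abelian $p$-group and $(G_i,V_i)$ basic, and every class of $Y$ is $\alpha$-regular.

The last condition means that commuting elements of $Y$ have commuting lifts in $\F_\alpha Y$. So $\F_\alpha Y$ is the tensor product of the twisted group algebras of the direct factors, and it suffices to show that $\alpha$ is trivial on each factor. As $\F^\times$ is uniquely $p$-divisible, $H^2(A,\F^\times)=0$ and $H^2(G_iV_i,\F^\times)=H^2(G_i,\F^\times)$. Cyclic groups, $SD_{16}$ and the Frobenius group of order $21$ have trivial Schur multiplier. For the non-trivial cohomology class of $D_8$, only two of the five conjugacy classes are regular, so that class does not occur. Thus $\F_\alpha Y\cong\F Y$.
\end{proof}

\subsection{The constant for larger primes}

By Example \ref{eg-sharp}, $\frac45$ is the best constant in Theorem \ref{intro-B} that is independent of $p$. We do not claim that it is the best constant for a fixed $p\ge7$. The subgroup of index $2$ in $\F_p^\times$ gives $k(GV)=\frac{p+3}{2p}|V|$, which suggests the following.

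\begin{que}
Let $p\ge7$, and let $(G,V)$ be a coprime pair with $k(GV)\ne|V|$. Is $k(GV)\le\frac{p+3}{2p}|V|$?
\end{que}

\end{document}
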